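\documentclass[twoside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\tr}{{\rm tr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\e}{{\rm e}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bg}{\bar\gamma}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{hypo}{Assumption}
\theoremstyle{remark}
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}

\title{\textbf{Fourier scaling of the steady heat flux in the XXZ chain driven by repeated interactions}}
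\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an XXZ chain of $N$ spins with anisotropy $\Delta>1$. Its two end spins interact repeatedly with thermal probes, in the limit of continuous interactions, and no noise acts in the bulk. Let $\gamma$ be the strength of the contacts and $\bg=\min(\gamma,1/\gamma)$. We prove that, at infinite reference temperature, the kinetic coefficient of the steady state is of order $\bg/N$, up to a power of $\log(N/\bg)$. This is the size dependence required by Fourier's law. The contacts, however, enter as a factor and not as a resistance in series, so that no bulk conductivity describes the steady state. We also prove a polynomial lower bound on the spectral gap of the driven chain. Finally we show that the isolated finite chain retains a magnetization gradient for a stretched exponential time.
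\end{abstract}

\section{Introduction}

This paper is about the size dependence of linear response in repeated interaction systems (RIS). In a RIS a quantum system $\cS$ meets a sequence of independent probes, each of which is used once \cite{BJM}. For finite dimensional $\cS$ and thermal probes, Bougron and Bruneau \cite{BB} established the Green-Kubo formula, the Onsager relations and the fluctuation theorem; see also \cite{BJP}, and \cite{JPW} for quantum dynamical semigroups. These results concern a fixed system $\cS$. They leave open the central question of the theory of heat conduction \cite{BLR}: if $\cS$ is a chain of length $N$ with a reservoir at each end, does the kinetic coefficient decay like $1/N$?

For clean chains with a quadratic hamiltonian it does not decay at all, see \cite{KP} for a RIS. The $1/N$ law has been derived when noise acts on every site \cite{BO,Z1}. The heat equation has also been derived for a chain in which every site is subject to a fast chaotic force \cite{CLO}. The difficulty is to treat a bulk which evolves only under its own time-independent hamiltonian.

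The standard quantum candidate is the easy-axis XXZ chain. Prosen and \v Znidari\v c \cite{PZ} found numerically that its steady flux scales like $1/N$ at small bias, see also \cite{Z2}. The steady state is known exactly at maximal bias \cite{P1}, but the chain is then an insulator and the solution gives no access to linear response. Much more is understood about the isolated infinite chain. There are lower bounds on its diffusion constant \cite{P2,MKP}, and generalized hydrodynamics predicts the value of this constant \cite{DBD,GV}. Such information does not determine the steady state, because the contacts destroy integrability and act for an infinite time. We know of no earlier proof of the $1/N$ scaling, even at the level of the exponent.

Our main result, Theorem \ref{thm:fourier}, is that the kinetic coefficient $G_N$ satisfies
\begin{equation}\label{eq:intro}
c\,\frac{\bg}{N}\ \le\ G_N\ \le\ C\,\frac{\bg}{N}\,\log^\kappa\frac{N}{\bg},\qquad \bg=\min(\gamma,\gamma^{-1}),
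\end{equation}
for every $\Delta>1$, uniformly in the length $N$ and in the strength $\gamma$ of the contacts. For fixed $\gamma$ this gives $G_N=N^{-1+o(1)}$. The dependence on $\gamma$ is not that of an ordinary conductor, for which $1/G_N$ would be of order $N+1/\bg$. Here the two resistances multiply. Related anomalies of finite easy-axis chains were seen numerically in \cite{PNL}.

The limits of the result should be stated at once. We do not remove the logarithm, so we do not prove that $NG_N$ converges. We work at infinite reference temperature. The heat exchanged with the probes is the Zeeman energy of the chain, which is the effective hamiltonian in the sense of \cite{BB}, and not its exchange energy.

The upper bound in (\ref{eq:intro}) is the hard one, and it rests on two ingredients. The first is an observable which is close to a linear magnetization profile and commutes with the hamiltonian of the chain up to an arbitrarily high power of $1/N$. It is guided by the single-file picture of \cite{MKlP,GV}, in which a frozen pattern of spins is shifted by ballistic excitations. The position of a spin should then be measured along the pattern and not along the lattice. We do so with an auxiliary spin of size $\log N$, a quantum analog of the carrier of the box-ball system \cite{TM}. It provides two exactly conserved densities which essentially never meet. Their sum is a quasi-local charge of the type found in \cite{IMP}, and our observable is their bilocal product, in the sense of \cite{BBL}.

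An almost conserved observable is of no use in the steady state if the relaxation time is exponentially long. The second ingredient excludes this. It is a Poincar\'e inequality with a polynomial constant, valid for \emph{all} observables supported in a window of the chain. It comes from a positive commutator built out of a fused Lax operator.

The lower bound in (\ref{eq:intro}) is much easier. It adapts the quadratic charge of \cite{P2} to the open chain.

Section \ref{sec:prelim} fixes the notation and collects what we need about Lax operators. Section \ref{sec:model} defines the model and its kinetic coefficient. The results are stated in Section \ref{sec:results} and proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Observables and norms}

All Hilbert spaces are finite dimensional. We write $\Tr$ for the trace and $\tr$ for the normalized trace. We set $\langle X,Y\rangle=\tr(X^*Y)$ and $\|X\|^2=\langle X,X\rangle$, while $\|X\|_\infty$ is the operator norm. For a set $I$ of sites, $E_I$ is the normalized partial trace over $I$, tensored with the identity. The maps $E_I$ are commuting orthogonal projections, and $E_x=E_{\{x\}}$.

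The Pauli matrices are $\sigma^1,\sigma^2$ and $\sigma=\sigma^3$, and $\sigma^\pm=(\sigma^1\pm i\sigma^2)/2$. The XXZ interaction is
\[
h_{xy}=\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y+\Delta\,\sigma_x\sigma_y .
\]
It commutes with $\sigma_x+\sigma_y$, and $E_xh_{xy}=0$. We always make the following assumption.

\begin{hypo}[{\bf EA}] The chain is easy-axis: $\Delta=\cosh\eta$ with $\eta>0$.
\end{hypo}

\noindent{\bf Notation.} Positive constants $c,C$ depend only on $\Delta$, and exponents $\kappa$ are absolute. They may change from line to line.

\subsection{Lax operators}

Let $j\in\frac12\mathbb N$ and $s=2j+1$. Let $\cV_j$ have the orthonormal basis $|m\rangle$, $m=-j,\ldots,j$, and put $W|m\rangle=m|m\rangle$. On $\cV_j\otimes\C^2$ let $w=W+\sigma/2$. The Lax operator $L^{(j)}(u)$ commutes with $w$. Its diagonal part is $\sin(u+i\eta w\sigma)$, and its two entries between $|m,\uparrow\rangle$ and $|m+1,\downarrow\rangle$ are both equal to
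\[
i\left(\sinh^2(\eta s/2)-\sinh^2\big(\eta(m+\tfrac12)\big)\right)^{1/2}.
\]
For real $u$ the operator $L^{(j)}(u)/|\sin(u+i\eta s/2)|$ is unitary, as one checks in each eigenspace of $w$. We write $L_x$ for a Lax operator acting on the auxiliary space and the site $x$.

These operators satisfy the $RLL$ relation with the six-vertex $R$-matrix \cite{KR,Fa}. We only use its derivative at equal arguments, which is Sutherland's equation:
\begin{equation}\label{eq:suth}
i[h_{12},L_2(u)L_1(u)]=2\sinh\eta\,\big(L_2'(u)L_1(u)-L_2(u)L_1'(u)\big),\qquad u\in\C.
\end{equation}
Equation (\ref{eq:suth}) is preserved by multiplication by a scalar function of $u$ and by a constant change of basis in the auxiliary space. By the Leibniz rule it is also preserved by products of solutions with different auxiliary spaces. The next lemma is an instance of the fusion procedure \cite{KRS}.

\begin{lemm}\label{lem:fusion} Let $v=u+i\eta/2$ and $d=\sin(v+i\eta)\sin(v-i\eta)$. Equation (\ref{eq:suth}) has a solution with auxiliary space $\cV_1\oplus\C$ of the form
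\[
\hat L(u)=\begin{pmatrix}U(u)&o(u)\\0&1\end{pmatrix},\qquad U=\frac{\sin v}{d}\,L^{(1)}(u),\qquad
o=\frac{\sinh^2\eta}{d}\begin{pmatrix}2\cos v\,\sigma^-\\-\sqrt{2\Delta}\,\sigma\\-2\cos v\,\sigma^+\end{pmatrix}.
\]
For real $u$ the operator $U(u)$ is unitary.
\end{lemm}

\begin{proof} Take $d^{-1}L^{(1/2)}(v-i\eta)L^{(1/2)}(v)$, where the two factors act on the same site and on two copies of $\cV_{1/2}$. Its matrix in the basis
\[
|{+}{+}\rangle,\quad (2\Delta)^{-1/2}\big(|{+}{-}\rangle+|{-}{+}\rangle\big),\quad |{-}{-}\rangle,\quad |{+}{-}\rangle-|{-}{+}\rangle
\]
is the stated one, by direct multiplication. We declare this basis orthonormal. For real $u$ one has $|d|=|\sin v|\,|\sin(u+3i\eta/2)|$, which gives the unitarity.
\end{proof}

\section{The boundary driven chain}\label{sec:model}

\subsection{Repeated interactions at the two ends}

Let $N\ge3$ and
\[
H=\sum_{x=1}^{N-1}h_{x,x+1},\qquad M=\sum_{x=1}^N\sigma_x .
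\]
The system $\cS$ has the hamiltonian $H+M$. The probes are two-level systems with hamiltonian $\sigma$. They come alternately from two reservoirs, attached to the sites $x=1$ and $x=N$, in the thermal states proportional to $\e^{\zeta_x\sigma}$. Thus $\zeta_1,\zeta_N$ are the thermal forces for the reference inverse temperature $0$.

A probe interacts with its site for a time $\tau$ through $\sqrt{2\gamma/\tau}\,(\sigma_x^+\sigma^-+\sigma_x^-\sigma^+)$, which is the coupling of the toy example of \cite{BB}. Since $M+\sigma$ is conserved, this cyclic RIS satisfies the Non-Entanglement assumption of \cite{BB}, with effective hamiltonian $M$.

As $\tau\to0$ the reduced dynamics converges to a quantum dynamical semigroup \cite{AP,KP}. The rotation generated by $M$ commutes with it and can be removed. The generator is then
\begin{equation}\label{eq:gen}
\cL_\zeta(\rho)=-i[H,\rho]+\gamma\sum_{x\in\{1,N\}}\sum_\pm\frac{1\pm\tanh\zeta_x}{2}\Big(\sigma_x^\pm\rho\,\sigma_x^\mp-\tfrac12\{\sigma_x^\mp\sigma_x^\pm,\rho\}\Big).
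\end{equation}
This is the model of \cite{PZ,Z2}, and we take (\ref{eq:gen}) as our definition.

At equilibrium $\cL_0=-\cA-\cD_1-\cD_N$, where $\cA=i[H,\cdot\,]$ is anti-self-adjoint. The map $\cD_x$ acts on the site $x$ only. It annihilates the identity, multiplies $\sigma_x$ by $\gamma$, and multiplies $\sigma_x^1,\sigma_x^2$ by $\gamma/2$. In particular
\begin{equation}\label{eq:D}
\tfrac\gamma2(1-E_x)\le\cD_x\le\gamma(1-E_x).
\end{equation}

\subsection{The kinetic coefficient}

By Theorem \ref{thm:gap} below, $0$ is a simple eigenvalue of $\cL_0$. For small $\zeta$ there is therefore a unique steady state $\rho_{+,\zeta}$, and it is analytic in $\zeta$. The steady energy flux into the right reservoir is $\gamma\big(\Tr(\rho_{+,\zeta}\sigma_N)-\tanh\zeta_N\big)$.

\begin{defi} The kinetic coefficient $G_N$ is the derivative of this flux with respect to $\zeta_1$, at $\zeta=0$.
\end{defi}

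For $\zeta_N=0$ write $\rho_{+,\zeta}=2^{-N}(1+\zeta_1f+O(\zeta_1^2))$. Then $f$ is self-adjoint and traceless, $\cL_0f=-\gamma\sigma_1$, and $G_N=\gamma\langle\sigma_N,f\rangle$. Equivalently,
\begin{equation}\label{eq:ness}
\cA f+\cD_1(f-M)+\cD_Nf=0,\qquad G_N=\langle M,\cD_Nf\rangle .
\end{equation}
Pairing (\ref{eq:ness}) with $M$, and then with $f$, gives
\begin{equation}\label{eq:ep}
G_N=-\langle M,\cD_1(f-M)\rangle=\langle f-M,\cD_1(f-M)\rangle+\langle f,\cD_Nf\rangle .
\end{equation}
The last expression is the entropy production to second order in $\zeta_1$. With (\ref{eq:D}) it yields
\begin{equation}\label{eq:ends}
\|(1-E_1)(f-M)\|^2+\|(1-E_N)f\|^2\le 2G_N/\gamma .
\end{equation}

\section{Linear response and relaxation}\label{sec:results}

Recall that $\bg=\min(\gamma,\gamma^{-1})$.

\begin{theo}[Fourier scaling]\label{thm:fourier} Suppose {\rm(EA)} holds. For all $N\ge3$ and $\gamma>0$,
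\[
c\,\frac{\bg}{N}\le G_N\le C\,\frac{\bg}{N}\,\log^\kappa\frac N\bg .
\]
\end{theo}

\begin{rema} Take $\gamma=N^{-a}$ with $|a|<1$. The resistance $1/\bg$ of the contacts is then much smaller than $N$. If the chain had a bulk conductivity, for instance one given by the Green-Kubo formula of the infinite chain, $NG_N$ would converge to it for all such $a$. Instead $G_N=N^{-1-|a|+o(1)}$.
\end{rema}

\begin{theo}[Relaxation]\label{thm:gap} Suppose {\rm(EA)} holds. For all $N\geq 3$, $\gamma>0$, $\omega\in\R$ and all traceless $X$,
\[
\|(\cL_0+i\omega)X\|\ge c\,\bg\,N^{-10}\|X\| .
\]
In particular $0$ is a simple eigenvalue of $\cL_0$, and the rest of its spectrum lies in ${\rm Re}\,z\le-c\,\bg N^{-10}$.
\end{theo}

The exponent is not optimal: numerical results indicate a gap of order $N^{-3}$ \cite{Z3}. Our third theorem explains why the contacts matter. Without them, a gradient does not relax on the diffusive time scale, nor on any polynomial one. For a chain of $n$ sites let
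\[
M^{\rm lin}_n=\sum_{x=1}^n\frac{n-x}{n-1}\,\sigma_x .
\]
Its component orthogonal to the total magnetization has a norm of order $\sqrt n$.

\begin{theo}[The isolated chain]\label{thm:frozen} Suppose {\rm(EA)} holds. For all $N\ge3$ and $t\in\R$,
\[
\big\|\e^{itH}M_N^{\rm lin}\e^{-itH}-M_N^{\rm lin}\big\|\le C\log^\kappa(N+|t|).
\]
\end{theo}

These theorems follow from two propositions about the hamiltonian alone.

\begin{prop}[Poincar\'e inequality]\label{prop:poincare} Let $H_+=\sum_{x=0}^nh_{x,x+1}$. If $X$ is traceless and acts on the sites $1,\ldots,n$, then for all $\omega\in\R$
\[
\|X\|\le Cn^4\,\big\|[H_+,X]-\omega X\big\| .
\]
\end{prop}

\begin{prop}[A slow observable]\label{prop:slow} There is $j_0=j_0(\Delta)$ with the following property. Let $j\ge j_0$ be an integer, $s=2j+1$, $n\ge s^2$ and $H_n=\sum_{x=1}^{n-1}h_{x,x+1}$. Then there is an operator $g$ on the sites $1,\ldots,n$ such that

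\noindent 1) $\|[H_n,g]\|\le Cn^3\e^{-cs}$,

\noindent 2) $\|g-M_n^{\rm lin}\|\le Cs^\kappa$,

\noindent 3) $\|(1-E_1)(g-\sigma_1)\|+\|(1-E_n)g\|\le Cs^\kappa/\sqrt n$.
\end{prop}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:poincare}}

We use the operators of Lemma \ref{lem:fusion} at $u=\pi/4$. Let $R=[H_+,X]-\omega X$, $\mathcal U=U_n\cdots U_1$ and $\varepsilon=\|[\mathcal U,X]\|$. We shall prove
\begin{equation}\label{eq:twosteps}
\varepsilon^2\le Cn^2\|X\|\,\|R\|\qquad\mbox{and}\qquad\|X\|\le Cn\,\varepsilon,
\end{equation}
which together give the proposition.

\medskip
\noindent{\bf The first inequality.} Let $\hat T=\hat L_{n+1}\cdots\hat L_0$. The triangular form and the unitarity of $U$ give $\|\hat T\|_\infty\le Cn$. Summing (\ref{eq:suth}) over the bonds,
\[
i[H_+,\hat T]=2\sinh\eta\,\big(\hat L'_{n+1}\hat L_n\cdots\hat L_0-\hat L_{n+1}\cdots\hat L_1\hat L_0'\big).
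\]
Let $e_{0},e_{\pm1}$ be the basis of $\cV_1$, and let $e$ be the fourth basis vector. Put $D_0=[\hat L_n\cdots\hat L_1,X]$. The last row of $D_0$ vanishes, and its upper left block is $[\mathcal U,X]$. Consider the column of operators
\[
D=[\hat T,X]e=U_{n+1}D_0\hat L_0e .
\]
By the Jacobi identity,
\[
i[H_+,D]=2\sinh\eta\,\big(U'_{n+1}D_0\hat L_0e-U_{n+1}D_0\hat L_0'e\big)+i\omega D+i[\hat T,R]e .
\]
Take the real part of the scalar product with $D$. The left-hand side and the term $i\omega D$ give zero. So does the term with $U'_{n+1}$, because $U^*U'$ is anti-self-adjoint. Hence
\begin{equation}\label{eq:flux}
\Big|\partial_{u'}\|D_0\hat L_0(u')e\|^2\Big|_{u'=u}\le C\|D\|\,\|[\hat T,R]\|\le Cn^2\|X\|\,\|R\|,
\end{equation}
where $D_0$ is kept fixed in the derivative.

The operator $D_0$ does not act on the site $0$, and the three entries $o_m$ of $o$ are traceless and mutually orthogonal. Therefore
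\[
\|D_0\hat L_0(u')e\|^2=\|D_0e\|^2+\sum_{m=0,\pm1}\|o_m(u')\|^2\,\|[\mathcal U,X]e_m\|^2 .
\]
Now $\|o_0(u)\|^2$ and $\|o_{\pm1}(u)\|^2$ are positive multiples of $|d|^{-2}$ and $|d|^{-2}(\cos^2u+\sinh^2\frac\eta2)$ respectively, with
\[
|d|^2=(\sin^2u+\sinh^2\tfrac{3\eta}2)(\sin^2u+\sinh^2\tfrac\eta2).
\]
All three have a strictly negative derivative at $u=\pi/4$. The left-hand side of (\ref{eq:flux}) is thus at least $c\,\varepsilon^2$.

\medskip
\noindent{\bf The second inequality.} Let $X_k=E_{[1,k]}X$ and $V_k=U_n\cdots U_{k+1}$, so that $X_0=X$ and $X_n=0$. By the definition of $\varepsilon$,
\[
\big\|(U_k\cdots U_1)X(U_k\cdots U_1)^*-V_k^*XV_k\big\|=\varepsilon .
\]
Take the normalized partial trace over $\cV_1$ and the sites $1,\ldots,k$. This gives $\|X_k-\tr_{\cV_1}V_k^*X_kV_k\|\le\varepsilon$, and consequently
\[
\|V_k^*X_kV_k-X_k\|^2=2\,{\rm Re}\,\langle X_k,X_k-\tr_{\cV_1}V_k^*X_kV_k\rangle\le2\varepsilon\|X\| .
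\]
We use this for $k-1$ and for $k$. Since $V_{k-1}=V_kU_k$ and $U_k$ commutes with $X_k$, the difference $Y=X_{k-1}-X_k$ satisfies
\[
\|V_k^*YV_k-U_kYU_k^*\|^2\le8\varepsilon\|X\| .
\]
As $E_kY=0$ and $V_k$ does not act on the site $k$, we get $\|E_k(U_kYU_k^*)\|^2\le8\varepsilon\|X\|$.

Consider the three operators on $\cV_1$ obtained by tracing $U\sigma U^*$ and $U\sigma^\pm U^*$ over the site. They change $W$ by $0$ and $\pm1$, so they are orthogonal. They are also nonzero. The first has a positive entry at $m=1$. The entry $m\to m+1$ of the one coming from $\sigma^+$ is a nonzero multiple of $\cos(u+i\eta(m+\frac12))$, and the third is its adjoint. Expanding $Y$ in $\sigma_k,\sigma_k^\pm$ we conclude that $\|E_k(U_kYU_k^*)\|\ge c\|Y\|$.

Hence $\|X_{k-1}-X_k\|^2\le C\varepsilon\|X\|$. These differences are orthogonal and add up to $X$, so $\|X\|^2\le Cn\varepsilon\|X\|$. This proves (\ref{eq:twosteps}).\qed

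\subsection{Proof of Theorem \ref{thm:gap}}

Let $\|X\|=1$ and $\varepsilon=\|(\cL_0+i\omega)X\|$. We may assume $\varepsilon\le\bg$. With $\cD=\cD_1+\cD_N$ we have $\langle X,\cD X\rangle\le\varepsilon$. By (\ref{eq:D}), the operator $X'=E_1E_NX$ satisfies
\[
\|X-X'\|\le C\sqrt{\varepsilon/\gamma},\qquad\|\cD X\|\le C\sqrt{\gamma\varepsilon}.
\]
The norm of $\cA$ is at most $CN$. It follows that $|\omega|\le CN$, and then that $\|(\cA-i\omega)X'\|\le CN\sqrt{\varepsilon/\bg}$.

Since $X'$ is traceless and acts on the sites $2,\ldots,N-1$, Proposition \ref{prop:poincare} gives $\|X'\|\le CN^5\sqrt{\varepsilon/\bg}$. Thus $1\le CN^5\sqrt{\varepsilon/\bg}$, which is the stated inequality. Finally, $\cL_0$ is dissipative and preserves the space of traceless operators. The claim on the spectrum follows by taking for $X$ an eigenvector.\qed

\subsection{Proof of Proposition \ref{prop:slow}}

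\noindent{\bf Step 1. The carrier.} We call $\cV=\cV_j$ the carrier and $W$ its level. Set
\[
L=\frac{L^{(j)}(0)}{i\sinh(\eta s/2)},\qquad\phi^\pm=\frac{\e^{\pm\eta w}}{2\sinh(\eta s/2)},\qquad\phi=\phi^++\phi^-,\qquad\psi=\phi^+-\phi^- .
\]
Then $L=L^*=L^{-1}$ commutes with $w$ and has diagonal part $\psi\sigma$. Therefore
\begin{equation}\label{eq:alg}
\{L,\sigma\}=2\psi,\qquad[L,W]=\psi-L\sigma .
\end{equation}
A spin $\sigma=\pm1$ which meets the carrier moves its level by $\sigma$ with probability $1-\psi^2$, and leaves it unchanged with probability $\psi^2$. We call the second event a stall. The function $\phi^+$ is exponentially small away from the top level, and $\phi^-$ away from the bottom level.

Let $\delta=-(2\sinh\eta)^{-1}[H_n,\cdot\,]$. In the identities for two sites below, $H_n$ is replaced by $h_{12}$. With the above normalization the Lax operator is $L-iu\phi-\frac{u^2}2\sigma\psi+O(u^3)$. Equation (\ref{eq:suth}) and its derivative at $u=0$ read
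\begin{align}
\delta(L_2L_1)&=\phi_2L_1-L_2\phi_1,\label{eq:S0}\\
\delta(\phi_2L_1+L_2\phi_1)&=\sigma_2\psi_2L_1-L_2\sigma_1\psi_1 .\nonumber
\end{align}
Taking the anticommutator of (\ref{eq:S0}) with $(\sigma_1+\sigma_2)/2$ and using (\ref{eq:alg}) gives
\[
\delta(\psi_2L_1+L_2\psi_1)=\sigma_2\phi_2L_1-L_2\sigma_1\phi_1+\phi_2\psi_1-\psi_2\phi_1 .
\]
The half sum and half difference of the last two identities are
\begin{equation}\label{eq:Spm}
\delta(\phi^\pm_2L_1+L_2\phi^\pm_1)=\pm\sigma_2\phi^\pm_2L_1\mp L_2\sigma_1\phi^\pm_1+\phi_2\phi^\pm_1-\phi^\pm_2\phi_1 .
\end{equation}

Let $T_x=L_x\cdots L_1$ and $W_x=T_x^*WT_x$, with $W_0=W$. For an operator $O$ on $\cV\otimes\C^2$ other than $L,\phi^\pm,\phi,\psi$, we write $O_x$ for $T_{x-1}^*OT_{x-1}$, where $O$ acts on the carrier and the site $x$. The two densities announced in the introduction are $q^\pm=L\phi^\pm$. By (\ref{eq:alg}),
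\begin{equation}\label{eq:qdiff}
q^+_x-q^-_x=\sigma_x+W_{x-1}-W_x .
\end{equation}
The two-dimensional blocks of $L$ are traceless, and $L=1$ on the two remaining states. Hence $\tr\,q^\pm=\bar q$, where $\bar q=\coth(\eta s/2)/2s$.

With $W^\pm=\max(\pm W,0)$, define
\[
Q^\pm=\sum_{x=1}^nq^\pm_x,\qquad Y=\sum_{1\le y<x\le n}(q^-_xq^+_y-q^+_xq^-_y),\qquad\hat Y=Y+W_n^-Q^+-W_n^+Q^- .
\]
The last two terms will make the right end reflecting, in the manner of \cite{Sk}.

\medskip
\noindent{\bf Step 2. The initial state of the carrier.} At the left end we need a carrier state concentrated far from the top and bottom levels. For Step 5 it must also be obtained by conditioning on an event which is not too rare.

Let $k=2j^2$. Start the level from the uniform distribution and drive it by $k$ independent fair signs, according to the rule of Step 1. Call $m_t$ the level and $S_t$ the sum of the signs after $t$ steps. Let $\bar S_t$ grow linearly from $0$ to $3j$ on $[0,k/2]$, and then decrease linearly to $2j$ at time $k$. Let
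\[
\Omega=\{|S_t-\bar S_t|\le j/10\ \mbox{ for all }t\le k\}.
\]
By Donsker's theorem, $\mathbb P(\Omega)\ge c$ for large $j$. Let $\rho$ be the law of $m_k$ conditioned on $\Omega$, viewed as a diagonal density matrix on $\cV$.

\begin{lemm}\label{lem:rho} One has $\rho(|W|>j/2)\le C\e^{-cs}$.
\end{lemm}

\begin{proof} Call the levels above $0.9j$ the top zone and those below $-0.9j$ the bottom zone. Let $a_t$, resp. $b_t$, be the sum of the signs which produced a stall in the top, resp. bottom, zone during the first $t$ steps.

For $m\ge1$ we have $\psi^2(m+\frac12)\ge\e^{2\eta}\psi^2(m-\frac12)$. This says that $\e^{-2\eta a_t}$ is a supermartingale. By symmetry so is $\e^{2\eta b_t}$. A stall outside the two zones has probability at most $C\e^{-cs}$ at each step. By Markov's inequality and a union bound, outside an event of probability $C\e^{-cs}$ we therefore have, for all $t\le t'\le k$,
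\[
m_t-m_0=S_t-a_t-b_t,\qquad a_{t'}-a_t\ge-j/10,\qquad b_{t'}-b_t\le j/10 .
\]

Assume these relations and $\Omega$. The level visits the top zone by time $k/2$, since otherwise $m_{k/2}-m_0\ge2.8j$. For $t'\in[k/2,k]$ let $t\le t'$ be the last such visit. Then $a_{t'}-a_t\le1$ and $S_{t'}-S_t\ge-1.2j$, so that
\[
m_{t'}\ge0.9j-1.2j-1-0.1j=-0.4j-1 .
\]
In particular $b$ is constant on $[k/2,k]$, and then $m_k\le j-0.8j+0.1j$. Thus $|m_k|\le j/2$ when $j\ge10$.
\end{proof}

We can now define the observable:
\begin{equation}\label{eq:g}
g=\frac12\sum_{x=1}^n\sigma_x+\frac{\Tr_\cV(\rho\,\hat Y)}{2\bar q\,(n-1)}-z,
\end{equation}
where the scalar $z$ makes $g$ traceless.

\medskip
\noindent{\bf Step 3. Proof of 1).} Let $\alpha,\beta$ be formal variables which commute with all operators and satisfy $\alpha^2=\beta^2=\alpha\beta+\beta\alpha=0$. Norm estimates below refer to each coefficient, in operator norm. Put
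\[
\bL=L+\alpha\phi^++\beta\phi^-,\qquad\bM=\phi+\alpha\sigma\phi^+-\beta\sigma\phi^-,\qquad\bK=1+\alpha W^++\beta W^- .
\]
Let $\bL_x,\bM_x$ act on the carrier and the site $x$, and let $\bT_x=\bL_x\cdots\bL_1$. Then $\|\bT_x\|_\infty\le Cn^2$, and $\hat Y$ is the coefficient of $\beta\alpha$ in $\bX=T_n^*\bK\bT_n$.

By (\ref{eq:S0}) and (\ref{eq:Spm}), the identity
\[
\delta(\bL_2\bL_1)=\bM_2\bL_1-\bL_2\bM_1
\]
holds in the coefficients of $1$, $\alpha$ and $\beta$. Every term in the coefficient of $\beta\alpha$ contains one of the products
\[
\phi_2^\mp\phi_1^\pm=\frac{\e^{\pm\eta(\sigma_1-\sigma_2)/2}}{4\sinh^2(\eta s/2)}=O(\e^{-\eta s}).
\]
Summing over the bonds,
\[
\delta\bT_n=\bM_n\bT_{n-1}-\bL_n\cdots\bL_2\bM_1+O(n\e^{-\eta s}).
\]
In the same way $\delta T_n^*=\phi_1L_2\cdots L_n-T_{n-1}^*\phi_n$. With $\bX'=L_2\cdots L_n\bK\,\bL_n\cdots\bL_2$ we obtain
\begin{equation}\label{eq:dX}
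\delta\bX=T_{n-1}^*\big(L_n\bK\bM_n-\phi_n\bK\bL_n\big)\bT_{n-1}+\big(\phi_1\bX'\bL_1-L_1\bX'\bM_1\big)+O(n\e^{-\eta s}).
\end{equation}

Consider $L\bK\bM-\phi\bK\bL$. Its constant term vanishes. The coefficients of $\alpha$ and $\beta$ are
\[
[L,W^\pm]\phi\pm L\sigma\phi^\pm-\phi\phi^\pm .
\]
On the subspace $w>0$ we have $W^+=W$ and $W^-=0$, and by (\ref{eq:alg}) both coefficients equal $-(L\sigma+\phi)\phi^-$. On the subspace $w<0$ both equal $(L\sigma-\phi)\phi^+$. In either case they are $O(\e^{-\eta s/2})$. The coefficient of $\beta\alpha$ only contains the products $W^\mp\phi^\pm=O(s\e^{-\eta s/2})$. The first term of (\ref{eq:dX}) is thus $O(sn^2\e^{-\eta s/2})$.

In the second term, the outer factors $\phi_1$ and $\bM_1$ are diagonal, and of size at most $C\e^{\eta(|m|-j)}$ at the level $m$. By Lemma \ref{lem:rho}, its partial trace against $\rho$ is $O(sn^2\e^{-cs})$. Since $H_n$ commutes with $\sum_x\sigma_x$ and $1/\bar q\le2s$, statement 1) follows.

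\medskip
\noindent{\bf Step 4. Proof of 2), and the right end.} From now on intervals have length at most $4n$. We write $X\approx X'$ if $X-X'$ is the sum of a scalar and of an operator of norm $\|\cdot\|$ at most $Cs^\kappa\sqrt n$.

For a function $F$ of $W$, let $PF$ be the normalized trace of $LFL$ over the site. Then $E_xF(W_x)=(PF)(W_{x-1})$. The matrix $P$ is a symmetric birth and death kernel on $s$ states. Its jump probabilities are at least $(1-\e^{-2\eta})/2$, and its holding probability at $m=j$ is at least $1/2$. Apart from the simple eigenvalue $1$, its spectrum therefore lies in $[-1+cs^{-2},1-cs^{-2}]$. Thus
\begin{equation}\label{eq:mix}
\|P^lF\|_\infty\le\sqrt s\,\e^{-cl/s^2}\|F\|_\infty\qquad\mbox{if }\tr F=0 .
\end{equation}

Let $O$ commute with $w$, with $\tr\,O=0$ and $\|O\|_\infty\le Cs^\kappa$. Its normalized trace $\bar O$ over the site is a function of $W$. Put $F=\sum_{l\ge0}P^l\bar O$. Then
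\begin{equation}\label{eq:mart}
O_x=\mu_x+F(W_{x-1})-F(W_x),\qquad E_x\mu_x=0,\qquad\|F\|_\infty+\|\mu_x\|_\infty\le Cs^\kappa .
\end{equation}
The operator $\mu_x$ does not act on the sites beyond $x$, so the $\mu_x$ are orthogonal. Hence $\sum_{x\in I}O_x$ has norm at most $Cs^\kappa\sqrt{|I|}$, for any interval $I$.

Set $\mathring q^\pm=q^\pm-\bar q$. Let $\mathring Q^\pm_I$ and $\mathring Y_I$ be defined like $Q^\pm$ and $Y$, with $\mathring q^\pm$ in place of $q^\pm$ and with all sums restricted to $I$. We claim that
\begin{equation}\label{eq:norms}
\|\mathring Q^\pm_I\|\le Cs^\kappa\sqrt{|I|},\qquad\|\mathring Y_I\|\le Cs^\kappa|I| .
\end{equation}
The first bound has just been proved. For the second, insert (\ref{eq:mart}) for the factor $\mathring q^\mp_x$. The terms $\mu_x\mathring Q^\pm_{I\cap[1,x-1]}$ are orthogonal, and the first bound controls each of them. After a summation by parts, the rest consists of $O(|I|)$ terms of norm at most $Cs^\kappa$.

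By (\ref{eq:qdiff}),
\[
Y=\mathring Y_{[1,n]}+\bar q\sum_{x=1}^n(n+1-2x)(\sigma_x+W_{x-1}-W_x).
\]
The terms involving the level add up to $\bar q(n-1)(W_0+W_n)-2\bar q\sum_{x=1}^{n-1}W_x$, and the last sum is $\approx0$. Moreover $\hat Y-Y\approx-\bar q\,nW_n$ by (\ref{eq:norms}). Hence
\[
\hat Y\approx\mathring Y_{[1,n]}+\bar q\sum_{x=1}^n(n+1-2x)\sigma_x+\bar q(n-1)W_0 .
\]
Since $\|\Tr_\cV(\rho X)\|\le\sqrt s\,\|X\|$ and $\Tr_\cV(\rho W_0)$ is a scalar, (\ref{eq:g}) becomes
\begin{equation}\label{eq:gapprox}
2\bar q(n-1)\,(g-M_n^{\rm lin})\approx Z^\rho,\qquad Z^\rho:=\Tr_\cV(\rho\,\mathring Y_{[1,n]}).
\end{equation}
As $g-M_n^{\rm lin}$ is traceless, (\ref{eq:norms}) gives 2).

The only terms of $\mathring Y_{[1,n]}$ which act on the site $n$ are $\pm\mathring q_n^\mp\mathring Q^\pm_{[1,n-1]}$. Therefore $(1-E_n)Z^\rho\approx0$, which gives the bound on $(1-E_n)g$ in 3).

\medskip
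\noindent{\bf Step 5. The left end.} It remains to prove $(1-E_1)Z^\rho\approx0$. We first treat a carrier which starts in the uniform state, where translation invariance can be used. Let $\E_a$ be the normalized partial trace over $\cV$ and the sites $1,\ldots,a$, and put $Z_\ell=\E_0\mathring Y_{[1,\ell]}$.

\begin{lemm}\label{lem:consistent} Let $I=(a,b]\subset[1,\ell]$ with $\ell\le4n$. Then $E_{[1,a]}E_{(b,\ell]}Z_\ell\approx Z_I$, where $Z_I$ is the translate of $Z_{b-a}$ to $I$.
\end{lemm}

\begin{proof} If $I_1$ lies immediately to the left of $I_2$, then
\begin{equation}\label{eq:split}
\mathring Y_{I_1\cup I_2}=\mathring Y_{I_1}+\mathring Y_{I_2}+\mathring Q^-_{I_2}\mathring Q^+_{I_1}-\mathring Q^+_{I_2}\mathring Q^-_{I_1}.
\end{equation}
Take first $I_1=[1,b]$, $I_2=(b,\ell]$ and apply $E_{I_2}$. By (\ref{eq:mix}), $E_{I_2}\mathring Q^\pm_{I_2}$ has operator norm at most $Cs^\kappa$, so the two cross terms are $\approx0$. In $\mathring Y_{I_2}$, for each $y$ we first sum over $x>y$ and trace out the sites beyond $y$. By (\ref{eq:mix}) again,
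\[
E_{I_2}\mathring Y_{I_2}=\sum_{y\in I_2}(P^{y-b-1}F^{(y)})(W_b)\qquad\mbox{with }\|F^{(y)}\|_\infty\le Cs^\kappa .
\]
This is a scalar up to $Cs^\kappa$. Hence $E_{(b,\ell]}\mathring Y_{[1,\ell]}\approx\mathring Y_{[1,b]}$.

Take next $I_1=[1,a]$, $I_2=I$ and apply $\E_a$. The term $\mathring Y_{I_1}$ gives a scalar. The term $\mathring Y_I$ gives $Z_I$, because $\E_a$ is invariant under conjugation by $T_a$. In a cross term write $\mathring Q^\mp_I=T_a^*Q'T_a$, where $Q'$ acts on $\cV$ and $I$. Since $L=L^*$,
\[
\E_a(\mathring Q^\mp_I\mathring Q^\pm_{I_1})=\tr_\cV(Q'\Theta),\qquad\Theta=E_{[1,a]}(T_a\mathring Q^\pm_{I_1}T_a^*)=\sum_{y=1}^aP^{a-y}F,
\]
where $F$ is the normalized trace of $L\mathring q^\pm L$ over the site. As $\tr F=0$ we have $\|\Theta\|_\infty\le Cs^\kappa$. The cross terms are thus $\approx0$.
\end{proof}

Let $\ell=n+k\le2n$. As $a$ runs over the multiples of $k+1$ in $[0,\ell]$, the operators
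\[
(1-E_{(a,a+k+1]})E_{[1,a]}Z_{2\ell}
\]
are orthogonal components of $Z_{2\ell}$. There are at least $\ell/(k+1)$ of them. By (\ref{eq:norms}), one has norm at most $Cs^\kappa\sqrt n$. Apply $E_{(a+\ell,2\ell]}$ to it and use Lemma \ref{lem:consistent}. After a translation we get
\begin{equation}\label{eq:left}
Z_\ell\approx E_{[1,k+1]}Z_\ell .
\end{equation}

We finally pass from the uniform state to $\rho$. Let $\Pi$ be the projection onto the event $\Omega$ for the spins $\sigma_1,\ldots,\sigma_k$. By the definition of $\rho$,
\[
E_{[1,k]}(T_k\Pi T_k^*)=s\,\mathbb P(\Omega)\,\rho .
\]
The translate of $Z^\rho$ to the sites $k+1,\ldots,\ell$ is therefore
\[
\mathbb P(\Omega)^{-1}E_{[1,k]}\big(\Pi\,\E_0\mathring Y_{(k,\ell]}\big).
\]
By (\ref{eq:split}) and (\ref{eq:norms}), $\E_0\mathring Y_{(k,\ell]}\approx Z_\ell$. By (\ref{eq:left}), this is $\approx$ an operator which does not act on the site $k+1$. Since $\mathbb P(\Omega)\ge c$, we conclude that $(1-E_1)Z^\rho\approx0$. Together with (\ref{eq:gapprox}) this completes the proof of 3).\qed

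\subsection{Proof of Theorem \ref{thm:frozen}}

Let $s$ be an odd integer of order $K\log(N+|t|)$, with $K=K(\Delta)$ large. If $s^2>N$, the claim follows from $\|M_N^{\rm lin}\|\le\sqrt N$. Otherwise Proposition \ref{prop:slow} with $n=N$ bounds the left-hand side by $2\|g-M_N^{\rm lin}\|+|t|\,\|[H,g]\|\le Cs^\kappa$.\qed

\subsection{Proof of Theorem \ref{thm:fourier}}

Both bounds come from one inequality for test observables. It plays the role of the Dirichlet and Thomson principles for non-reversible Markov chains, see \cite{GL}.

\begin{lemm}\label{lem:test} Suppose that $\cA g=b_1+b_N+r$, with $E_1b_1=E_Nb_N=0$. For $\theta\in\{0,1\}$ let
\[
\mathcal N_\theta=\sqrt\gamma\,\big(\|(1-E_1)(g-\theta M)\|+\|(1-E_N)g\|\big)+\frac{\|b_1\|+\|b_N\|}{\sqrt\gamma}.
\]
Then
\[
\big|\theta G_N+\langle b_1,\sigma_1\rangle\big|\le\sqrt{2G_N}\,\mathcal N_\theta+\|r\|\,\|f\| .
\]
\end{lemm}

\begin{proof} Pair (\ref{eq:ness}) with $g$. Using $\langle b_1,M\rangle=\langle b_1,\sigma_1\rangle$ and the first equality in (\ref{eq:ep}), we find
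\[
\theta G_N+\langle b_1,\sigma_1\rangle=\langle g-\theta M,\cD_1(f-M)\rangle+\langle g,\cD_Nf\rangle-\langle b_1,f-M\rangle-\langle b_N,f\rangle-\langle r,f\rangle .
\]
The first four terms only involve $(1-E_1)(f-M)$ and $(1-E_N)f$. Apply (\ref{eq:D}) and (\ref{eq:ends}).
\end{proof}

\noindent{\bf The upper bound.} Since $\cL_0f=-\gamma\sigma_1$, Theorem \ref{thm:gap} gives $\|f\|\le CN^{10}\bg^{-2}$. Let $s$ be an odd integer of order $K\log(N/\bg)$. We take $K=K(\Delta)$ so large that $s\geq 2j_0+1$ and
\[
CN^3\e^{-cs}\|f\|\le\bg/N,
\]
with the constants of Proposition \ref{prop:slow}, 1). Suppose first that $s^2\le N-2$.

If $\gamma\le1$, let $g$ be given by Proposition \ref{prop:slow} with $n=N$. Take $b_1=b_N=0$ and $r=\cA g$. Then $\mathcal N_1^2\le C\gamma s^\kappa/N$.

If $\gamma>1$, let $g'$ be given by Proposition \ref{prop:slow} on the sites $2,\ldots,N-1$, and let $g=\sigma_1+g'$. Take
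\[
b_1=i[h_{12},g'-\sigma_2],\qquad b_N=i[h_{N-1,N},g'],
\]
and let $r$ be the contribution of the inner bonds. The operators $g'-\sigma_2$ and $g'$ do not act on the sites $1$ and $N$. Hence $E_1b_1=E_Nb_N=0$. Moreover $\langle b_1,\sigma_1\rangle=0$, because $E_1[h_{12},\sigma_1]=0$. By 3) of Proposition \ref{prop:slow},
\[
\|b_1\|+\|b_N\|\le C\big(\|(1-E_2)(g'-\sigma_2)\|+\|(1-E_{N-1})g'\|\big)\le Cs^\kappa/\sqrt N .
\]
The first two terms of $\mathcal N_1$ vanish, so $\mathcal N_1^2\le Cs^\kappa/(\gamma N)$.

In both cases Lemma \ref{lem:test} gives $G_N\le\sqrt{2G_N}\,\mathcal N_1+\bg/N$, and therefore $G_N\le C\bg s^\kappa/N$.

If $s^2>N-2$ it is enough to show $G_N\le C\bg$. This follows from the same lemma, with $g=M$ when $\gamma\le1$, and with $g=\sigma_1$, $b_1=\cA\sigma_1$ when $\gamma>1$.

\medskip
\noindent{\bf The lower bound.} Close the chain into a ring by adding four sites, among them $0$ and $N+1$. Let $\tilde H$ and $\tilde M$ be the hamiltonian and the magnetization of the ring. The energy current
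\[
\tilde Q=\sum_xi[h_{x-1,x},h_{x,x+1}]
\]
commutes with $\tilde H$ \cite{ZNP} and with $\tilde M$. Following \cite{P2} we consider $\tilde g=\tilde M\tilde Q$. Let $E$ be the normalized partial trace over the added sites, and $g=E\tilde g$.

From $E[\tilde H,\tilde g]=0$ we get $\cA g=b_1+b_N$, with
\[
b_1=-iE[h_{01},\tilde g],\qquad b_N=-iE[h_{N,N+1},\tilde g].
\]
A commutator with $h_{01}$ has zero trace over the sites $0$ and $1$, so $E_1b_1=0$. Likewise $E_Nb_N=0$.

We have $[h_{01},\tilde g]=\tilde M[h_{01},\tilde Q]$, where the last factor is bounded uniformly in $N$. Also $\|\tilde M\|+\|\tilde Q\|\le C\sqrt N$. It follows that $b_1$, $b_N$, $(1-E_1)g$ and $(1-E_N)g$ all have norm at most $C\sqrt N$. Thus $\mathcal N_0^2\le CN/\bg$.

Finally let $J=i[h_{01},\sigma_1]=2(\sigma_0^1\sigma_1^2-\sigma_0^2\sigma_1^1)$. The terms of $\tilde Q$ which flip exactly the spins $0$ and $1$ are $\Delta(\sigma_{-1}+\sigma_2)J$. Hence
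\[
\langle b_1,\sigma_1\rangle=\langle\tilde Q,\tilde MJ\rangle=2\Delta\|J\|^2=16\Delta .
\]
Lemma \ref{lem:test} with $\theta=0$ and $r=0$ gives $16\Delta\le C\sqrt{G_NN/\bg}$, which is the lower bound.\qed

\end{document}
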